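\documentclass[10pt]{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amsmath,amssymb,enumitem}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\co}{\mathfrak o}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Rae}{\bR_{\an,\exp}}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\jet}{jet}

\title{Nested Exponentials and Non-Transserial o-Minimal Theories}
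\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 03C64; Secondary 12J10, 26A12, 39B22}
\keywords{exponentially bounded structure, half-exponential, Hardy field, levelled structure, nested transseries, o-minimality, transserial theory}

\begin{document}

\begin{abstract}
We construct exponentially bounded o-minimal structures whose asymptotics are not described by logarithmic-exponential transseries. We show that $\Rae$ stays o-minimal and levelled when it is expanded by any increasing analytic family of solutions $f\sim\sqrt x$ of the nested equation $f(x)=\sqrt x+e^{f(\log x)}$. The theory of the expansion is not transserial in the sense of Freni, and its Hardy field does not embed into the transseries. The construction applies to a whole class of nested equations. The same argument shows that an analytic half-exponential generates an exponentially bounded o-minimal structure which is not levelled.

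The main step is an independence theorem for Taylor coefficients at infinite points. It is proved by perturbing the logarithm of a model of $T_{\an,\exp}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal R$ be an o-minimal expansion of the real exponential field. We write $\exp_k$ and $\log_k$ for iterates, and $\dagger f=(\partial f/\partial s)/f$ for the logarithmic derivative in the last variable $s$. There are three natural ways to say that $\mathcal R$ has the asymptotic behaviour of $\Rae$. One calls $\mathcal R$
\begin{enumerate}[label=(R\arabic*)]
\item \emph{exponentially bounded} if every definable unary function is eventually bounded by some $\exp_k$;
\item \emph{levelled} (Marker and Miller \cite{MM}) if every definable unary $f$ tending to $+\infty$ satisfies $\log_kf\sim\log_lx$ for some $k,l$;
\item \emph{transserial} (Freni \cite{Freni}) if for every definable $f(\bar x,s)$ there is $m$ with the following property: whenever $M$ is a model of the theory, $O$ is a proper $\mathrm{Th}(\mathcal R)$-convex subring \cite{DL} and $\bar x$ is a tuple in $M$, one has $\min_{k\le m}|\dagger^kf(\bar x,s)|<1$ for all large enough $s\in O$.
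\end{enumerate}
Replacing ``$<1$'' by ``$\in O$'' in (R3) gives \emph{weak} transseriality. Both (R2) and (R3) imply (R1).

Freni proves that (R3) is exactly the condition under which a certain description of types holds in weakly immediate and in residual extensions $E\prec E_*$. The description is that finitely many translations, sign changes and logarithms take any element of $E_*$ to some $z$ with $v(z-E)\subseteq v(E)$ \cite[Thm.~A]{Freni}. He verifies (R3) for simply exponential theories. In a parallel line of work, Hardy fields of o-minimal structures have been embedded into the field $\bT$ of logarithmic-exponential transseries. This is known for $\Rae$ \cite{DMM97}, for exponential expansions of many quasianalytic structures \cite{RSS}, and for the Pfaffian closure of the real field \cite[Cor.~13.4]{ADHmax}.

The question left by these results is whether they are instances of a general theorem. Does o-minimality, together with the growth condition (R1), force transserial behaviour? We show that it does not.

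The formal theory suggests where to look. The equations
\begin{equation}\label{eq:classical}
f(x)=\sqrt x+e^{f(\log x)}\qquad\text{and}\qquad f(x)=x+e^{f(\log_2x)}
\end{equation}
lead to infinitely nested expressions such as $\sqrt x+e^{\sqrt{\log x}+e^{\sqrt{\log_2x}+\cdots}}$, which have moderate growth but do not belong to $\bT$. Such nested transseries were studied by van der Hoeven \cite{vdH} and Schmeling \cite{Sch}, and in the surreal numbers by Bagayoko and van der Hoeven \cite[Sec.~8]{BvdH}. A nested expression does not determine a single solution, but a continuum of them. The second equation in \eqref{eq:classical} is the example that \cite{Freni} gives of a configuration excluded from $\bT$.

Let $\cH$ be the Hardy field of $\Rae$. Let $\psi\in\cH$ tend to $+\infty$ with $\psi=o(\log x)$, and write $\psi_n$ for its iterates. We consider the equation
\begin{equation}\label{eq:nested}
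f(x)=x+\exp f(\psi(x)).
\end{equation}
The equations \eqref{eq:classical} correspond to $\psi=\sqrt{2\log x}$, after the substitution $x\mapsto x^2$, and to $\psi=\log_2x$. We use the following terms.
\begin{enumerate}[label=(S\arabic*)]
\item An \emph{asymptotic solution in $\cH$} is a sequence $(f_n)$ in $\cH$ with $f_n=\psi_n+\exp f_{n+1}$ and $f_n\sim\psi_n$ for all $n$.
\item An \emph{analytic family of solutions} is a function $F(x,t)$ on a strip $[x_*,\infty)\times[0,1]$, analytic on a neighbourhood of it, with $\partial_tF>0$, such that $F(x,t)=x+\exp F(\psi(x),t)\le2x$ for all large $x$ and all $t$.
\end{enumerate}

\begin{thmA}\label{thm:A}
Suppose that \eqref{eq:nested} has no asymptotic solution in $\cH$. Then it has analytic families of solutions, and for every such family $F$ the structure $(\Rae,F)$
\begin{enumerate}
\item is o-minimal;
\item is levelled, and hence exponentially bounded;
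\item is not transserial, nor even weakly transserial.
\end{enumerate}
The hypothesis holds for $\psi=\sqrt{2\log x}$ and for $\psi=\log_2x$. In these two cases the Hardy field of $(\Rae,F)$ does not embed into $\bT$ as an ordered exponential field.
\end{thmA}

Thus transseriality cannot be recognized from the levels of the definable germs. No genericity is required of $F$. The same proof separates (R1) from (R2).

\begin{thmA}\label{thm:B}
Let $h$ be an increasing function, analytic near a half-line $[x_*,\infty)$, with $h(h(x))=e^x$ for large $x$. Then $(\Rae,h|_{[x_*,\infty)})$ is o-minimal and exponentially bounded, but not levelled. Every definable $f$ tending to $+\infty$ satisfies $\log_kf\sim\log_lx$ or $\log_kf\sim\log_lh$ for some $k,l$.
\end{thmA}

Such functions $h$ exist by Kneser's theorem \cite{Kneser}. Fu \cite{Fu} has studied, under an unproved regularity hypothesis, the o-minimality of $\Rae$ expanded by an Abel function of $\exp$. That expansion defines a half-exponential, but it is not exponentially bounded.

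\smallskip

Both theorems come from one inequality (Proposition~\ref{prop:inequality}). In the nested case it says the following. In an elementary extension, the values at an $n$-tuple of terms in $F$ and its derivatives occupy at most $n$ growth classes, where $x$ and $y$ are in the same class if $\log_kx\asymp\log_ly$ for some $k,l$.

To prove this we show that the Taylor coefficients of $F$ at an infinite point are independent in the sense of $T_{\an,\exp}$ (Proposition~\ref{prop:independence}). A dependence would involve only finitely many logarithms, so it would survive a perturbation of the logarithm far down in the nested expansion. Higher derivatives are more sensitive to such a perturbation than lower ones. One can therefore preserve the type of the lower coefficients while changing that of the next one, and this rules out the dependence.

Several ingredients have precedents. Counting values to control exponentials goes back to Wilkie \cite{W96}. That one field carries many logarithms is a theme of \cite{Kuhlmann,BKMM}. Le Gal \cite{LeGal} deduced o-minimality from the independence of jets, for generic functions on a compact interval. The passage from finiteness to o-minimality in Section~\ref{sec:omin} rests on Wilkie's theorem of the complement \cite{W99}, and on ideas of Khovanskii \cite{Kh} and Lion \cite{Lion}.

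\section{Towers}

In this section we fix conventions and show that infinite logarithmic scales use up rank.

\subsection{Conventions}
Let $T$ be the theory of $\Rae$, with symbols for the restricted analytic functions, $\exp$ and $\log$. Let $M\models T$, and let $K$ be an elementary substructure. Both contain $\bR$. An element is called \emph{infinite} if it is greater than $\bR$.

We write $\cO$ for the ring of finite elements, $\co$ for the ideal of infinitesimals and $v$ for the associated valuation. The relations $y\preceq z$, $y\prec z$, $y\asymp z$ and $y\sim z$ mean $y\in z\cO$, $y\in z\co$, $vy=vz$ and $y-z\prec z$. The definable closure $K\gen{\bar a}$, the rank $\rk$ and the word \emph{independent} refer to $T$, even when $M$ carries more structure. For infinite $x$, evaluation at $x$ is an isomorphism $\cH\to\bR\gen x$.

We use the following known facts.
\begin{enumerate}[label=(F\arabic*)]
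\item\label{F1} $T$ is o-minimal and has quantifier elimination, and $K\gen{\bar a}$ consists of the values at $\bar a$ of terms over $K$. A model of $T_\an$ is made into a model of $T$ by any isomorphism of ordered groups $\exp:(M,+)\to(M^{>0},\cdot)$ which extends the restricted exponential and satisfies $\exp z>z^n$ for $z>n^2$, $n\ge1$ \cite[Sec.~4]{DMM94}.
\item\label{F2} For models $K\subseteq L$ of $T_\an$, the dimension $\dim_\bQ(vL/vK)$ is at most the $T_\an$-rank of $L$ over $K$ (\cite[Sec.~3]{DMM94}, \cite[Sec.~5]{D97}).
\item\label{F3} The germs in $\cH$ are eventually analytic \cite{DM}, the ordered exponential field $\cH$ embeds into $\bT$ \cite{DMM97}, and $\Rae$ is levelled \cite{MM}.
\end{enumerate}

\subsection{Counting values}

\begin{lemma}\label{lem:count}
Let $\bar b$ be a finite tuple with $\rk(K\gen{\bar b}/K)\le r$. Let $(\mu_i)_{i\in I}$ be positive elements whose values are $\bQ$-linearly independent over $vK$. Then there is a finite $I_0\subseteq I$ with the following property.

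Let a field $L$ be obtained from $K(\bar b)$ by successively adjoining $\log\mu_i$, for $i$ in a finite set $I_1$, where each $\mu_i$ lies in the field already obtained. Then $v\mu_i\in vL$ for at most $r$ indices $i\notin I_0\cup I_1$.
\end{lemma}

\begin{proof}
Choose $\bar a$ of length at most $r$ with $\bar b$ in $K\gen{\bar a}$, and let $L_0$ be the $T_\an$-closure of $K(\bar a)$. Evaluate fixed terms giving $\bar b$, and then adjoin the prescribed logarithms, taking the $T_\an$-closure after each use of $\exp$ or $\log$. This gives a chain $L_0\subseteq\dots\subseteq L_s$ with $L\subseteq L_s$. Here $L_j$ is generated over $L_{j-1}$ by a pair $u_j,\exp u_j$, one member of which lies in $L_{j-1}$. Put $\Gamma_j=vK+\sum_{i\le j}\bQ\,v(\exp u_i)$.

If $\Gamma_j=\Gamma_{j-1}$, there is $u\in K+\sum_{i<j}\bQ u_i$ with $u_j-u$ finite. Both $u$ and $\exp u$ lie in $L_{j-1}$. On bounded intervals $\exp$ is a $T_\an$-definable injection, so $L_j=L_{j-1}$. Hence $L_s$ has $T_\an$-rank at most $r+\dim(\Gamma_s/vK)$ over $K$, and \ref{F2} gives $\dim(vL_s/\Gamma_s)\le r$.

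Let $\Gamma$ be the group $\Gamma_j$ reached once $\bar b$ has been evaluated. It has finite dimension over $vK$. So there is a finite $I_0$ such that every combination of the $v\mu_i$ lying in $\Gamma$ involves only indices in $I_0$. Since $\Gamma_s=\Gamma+\sum_{i\in I_1}\bQ\,v\mu_i$, the $v\mu_i$ with $i\notin I_0\cup I_1$ are linearly independent over $\Gamma_s$.
\end{proof}

The next notion is a version of the infinite essential logarithmic scales of \cite{Freni}.

\begin{definition}
A \emph{tower over $K$} is a sequence $\mu_0\succ\mu_1\succ\cdots$ of infinite elements with $v\mu_n\notin vK$ and $\log\mu_n-\mu_{n+1}\in K$ for all $n$. Two towers are \emph{disjoint} if no term of one has the same value as a term of the other.
\end{definition}

\begin{remark}\label{rmk:restart}
All the terms of a tower lie in $K\gen{\mu_0}$. If $0<z\asymp\mu_n$, then $z$ begins a tower with the same values as $(\mu_k)_{k\ge n}$. Indeed, put $z_n=z$ and $z_{k+1}=\log z_k-(\log\mu_k-\mu_{k+1})$. Then $z_k-\mu_k$ is finite for $k>n$.
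\end{remark}

\begin{lemma}\label{lem:towers}
Let $\mu^1,\dots,\mu^s$ be pairwise disjoint towers over $K$. Then:
\begin{enumerate}
\item the values $v\mu^j_n$ are $\bQ$-linearly independent over $vK$;
\item the elements $\mu^1_0,\dots,\mu^s_0$ are independent over $K$;
\item $\mu^1$ is a tower over $K\gen{\mu_0^2,\dots,\mu^s_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A relation $\sum q_{jn}v\mu^j_n\in vK$ gives $\sum q_{jn}\mu^j_{n+1}\in K+\cO$, by taking logarithms. If the relation is non-trivial, this sum has the value of its dominant term. That value is negative and outside $vK$, a contradiction.

(2) Apply Lemma~\ref{lem:count} to $\bar b=(\mu^j_0)_j$. Adjoining $\log\mu^j_n$ for all $j$ and all $n<N$ produces the $s$ elements $\mu^j_N$. For large $N$ this forces $\rk(K\gen{\bar b}/K)\ge s$.

(3) Suppose that a positive $z\in K\gen{\mu_0^2,\dots,\mu_0^s}$ has the value of a term of $\mu^1$. Replace $\mu^1$ by the tower of Remark~\ref{rmk:restart} beginning at $z$. This contradicts (2).
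\end{proof}

\section{Solutions of the functional equations}\label{sec:solutions}

In this section we collect the estimates on which the rest depends. We treat the two theorems together, through the equation
\begin{equation}\label{eq:common}
F(x,t)=c(x)+\mu(x,t),\qquad \mu(x,t)=\exp F(\psi(x),t),
\end{equation}
which holds for large $x$ in both of the following cases.
\begin{enumerate}
\item[(N)] $F$ and $\psi$ are as in Theorem~\ref{thm:A}, and $c(x)=x$. We put $d=2$ and $\iota=(0,1)\in\bN^2$.
\item[(H)] $F$ is the inverse of the function $h$ of Theorem~\ref{thm:B}, on a half-line where it is analytic with $F'>0$. Then $F\circ F=\log$ eventually, so $F$ commutes with $\log$. Here $c=0$, $\psi=\log$, the variable $t$ is absent, $d=1$ and $\iota=1\in\bN$.
\end{enumerate}
The restrictions of $F$ to bounded parts of its domain are definable in $\bR_\an$. So we may enlarge the left endpoint of the domain, which we call $x_*$, and we assume $x_*>1$.

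We shall argue by \emph{descent}. If an estimate passes from $\psi(x)$ to $x$ for all large $x$, and holds on a long enough compact initial part of the domain, then it holds everywhere.

\begin{lemma}\label{lem:estimates}
Each of the following holds for large $x$, uniformly in $t$:
\begin{enumerate}
\item $\psi(x)^k\le\mu\le x^{1/k}$, for any given $k\ge1$;
\item $|\partial^\alpha F|\le x^{1/2}$, for any given $\alpha\ne0$;
\item $\partial^\iota F\ge2x^{-3}$.
\end{enumerate}
Moreover, $\partial_tF\ge\psi(x)^2$ for large $x$ in case \textup{(N)}, and $F'$ is bounded in case \textup{(H)}.
\end{lemma}

\begin{proof}
(1) In case (N) we have $e^{\psi}\le\mu\le e^{2\psi}$, which suffices.

In case (H), $F$ is increasing and $F\circ F=\log$, so $D(x)=x-F(x)$ is eventually positive. It satisfies $D(x)=x(1-e^{-D(\log x)})$. For $0<\gamma\le1$, the bound $D(\log x)\ge\gamma$ therefore gives $D(x)\ge\gamma x/2$. By descent, $F(x)\le(1-\gamma/2)x$ eventually, for some such $\gamma$. Applying \eqref{eq:common} twice gives first $F(x)=o(x)$ and then $F(x)=x^{o(1)}$. Hence also $\log x=F(F(x))=F(x)^{o(1)}$.

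(2) Put $y=\psi(x)\le\log x$. The derivatives of $\psi$ of positive order tend to $0$, since $\cH$ is a Hardy field. Differentiating \eqref{eq:common} gives
\[
\partial^\alpha F(x,t)=\partial^\alpha c(x)+\mu(x,t)\big(\psi'(x)^{\alpha_1}(\partial^\alpha F)(y,t)+P_\alpha\big).
\]
Here $P_\alpha$ is a polynomial in those derivatives of $\psi$ and in the $(\partial^\beta F)(y,t)$ with $0<|\beta|<|\alpha|$. By induction on $|\alpha|$ and by (1), there is $k$ such that
\[
|\partial^\alpha F(x,t)|\le1+x^{1/8}\big(|(\partial^\alpha F)(y,t)|+y^k\big)
\]
for large $x$. So the bound $|\partial^\alpha F|\le Cx^{1/4}$ passes from $y$ to $x$, beyond a threshold which does not depend on $C\ge1$. Descent gives (2).

For the remaining assertions, in case (N) we have $\partial_tF(x,t)=\mu(x,t)\,\partial_tF(y,t)$. By descent $\partial_tF$ has a positive lower bound, and then $\partial_tF\ge\psi^2$ eventually by (1). In case (H) we have $F'(x)=F(x)F'(\log x)/x$ with $1\le F(x)\le x$. By descent, $C^{-1}x^{-2}\le F'\le C$ for some $C$.
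\end{proof}

From now on $M$ is an elementary extension of $(\Rae,F)$.

\begin{lemma}\label{lem:close}
Let $x,x'$ be infinite, with $\log_kx\asymp\log_kx'$ for some $k\ge0$. Then $\psi_n(x)-\psi_n(x')\preceq\exp(-\psi_n(x))$ for all large $n$.
\end{lemma}

\begin{proof}
The difference $\log_{k+1}x-\log_{k+1}x'$ is finite. For $j\ge1$, the germ $\log_{j-1}\circ\,\psi\circ\exp_j\in\cH$ is positive and at most the identity, so its derivative is bounded. Hence if $\log_jx-\log_jx'$ is finite, so is $\log_{j-1}\psi(x)-\log_{j-1}\psi(x')$. After $k+1$ applications of $\psi$ we may thus assume that $x-x'$ is finite. As $\psi'=O(1/x)$, we get $\psi(x)-\psi(x')\preceq1/x\le\exp(-\psi(x))$. This last step can be repeated.
\end{proof}

\begin{definition}
Let $\rho=\log$ in case (N) and $\rho=F$ in case (H), with iterates $\rho_k$. For infinite $x,y$, write $x\approx y$ if $\rho_k(x)\asymp\rho_l(y)$ for some $k,l$.
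\end{definition}

The map $\rho$ preserves $\asymp$. In case (H) this follows from $F=\exp\circ F\circ\log$ and the bound on $F'$. So $\approx$ is an equivalence relation, whose classes we call \emph{growth classes}. By \ref{F3}, the infinite elements of $\bR\gen x$ all lie in the growth class of $x$. Also, $x\approx y$ implies $y<\exp_kx$ for some $k$.

An \emph{infinite point} is a point $p=(x,t)$ of the domain of $F$ in $M$ with $x$ infinite. We attach to it the elements
\begin{equation}\label{eq:mu}
x_n=\psi_n(x),\qquad\mu_n=\mu(x_n,t),\qquad\text{so that}\qquad\log\mu_n=c(x_{n+1})+\mu_{n+1}.
\end{equation}
By Lemma~\ref{lem:estimates}, $x_{n+1}^k\le\mu_n\le x_n^{1/k}$ for all $k\ge1$.

\begin{lemma}\label{lem:istower}
The sequence $(\mu_n)$ lies in the growth class of $x$, and it is a tower over $\bR\gen x$.
\end{lemma}

\begin{proof}
In case (N) we have $\log\mu_n\sim x_{n+1}$, so $\mu_n\approx x$. Suppose that $0<z\in\bR\gen x$ and $z\asymp\mu_n$. Put $f_0=\log z$ and $f_{k+1}=\log(f_k-x_{n+1+k})$. By induction, $f_k-F(x_{n+1+k},t)$ is finite. Under the isomorphism $\bR\gen x=\bR\gen{x_{n+1}}\cong\cH$, the sequence $(f_k)$ becomes an asymptotic solution, contrary to hypothesis.

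In case (H) we have $\mu_n=\rho_{2n+1}(x)\approx x$. Moreover $\log_k\mu_n=\mu_{n+k}$ and $x_{n+k+1}\prec\mu_{n+k}\prec x_{n+k}$. So no iterated logarithm of $\mu_n$ has the value of an iterated logarithm of $x$. As $\Rae$ is levelled, $v\mu_n\notin v\bR\gen x$.
\end{proof}

\section{Taylor coefficients at an infinite point}\label{sec:taylor}

Throughout this section we fix an infinite point $(x,t)$ and a $T$-elementary substructure $K$ of $M$. We assume that $x\in K$ and that $(\mu_n)$ is a tower over $K$. The main result is Proposition~\ref{prop:independence}.

\subsection{Taylor series along the tower}\label{ssec:series}
Let $X=(\xi,\tau)$ in case (N) and $X=\xi$ in case (H). We write $[G]_\alpha$ for the coefficient of $X^\alpha$ in a formal series $G$, and $[G]_S=([G]_\beta)_{\beta\in S}$. Let
\[
\cO_n=\{z\in M:|z|\le x_n^k\text{ for some }k\in\bN\},
\]
and let $\co_n$ be its maximal ideal. Then $\co_n\subseteq\co_{n+1}\subseteq\cO_{n+1}\subseteq\cO_n$, and $1/\mu_n\in\co_{n+1}$.

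Let $F_n$ be the Taylor series of $F$ at $(x_n,t)$. By Lemma~\ref{lem:estimates}, $[F_n]_\iota$ is a positive unit of $\cO_n$, and
\begin{equation}\label{eq:flat}
F_n\in\cO_n[[X]],\qquad \exp(-F_{n+1})\in\mu_n^{-1}\cO_{n+1}[[X]]\subseteq\co_{n+1}[[X]].
\end{equation}

Let $\chi=\psi^{-1}$, and let $\theta_n\in\xi K[[\xi]]$ be the Taylor series of $\chi(x_{n+1}+\xi)-x_n$. Its coefficients lie in $\cO_n$. Indeed, $\chi^{(i)}\circ\psi$ is obtained from the identity by applying $(1/\psi')\,d/dx$ repeatedly, and $1/\psi'=O(x^2)$, so it is a polynomially bounded germ. We write $G\circ\theta_n$ for the substitution of $\theta_n$ for $\xi$.

For a series $G$ over any model of $T$ extending $K$, define
\[
G_0=G,\qquad G_{n+1}=\log\big(G_n-c(x_n+\xi)\big)\circ\theta_n,
\]
as long as the elements $\nu_n=[G_n]_0-c(x_n)$ are positive. By \eqref{eq:common}, the series $G=F_0$ gives $G_n=F_n$. For $\alpha\ne0$ we have
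\begin{equation}\label{eq:affine}
[G_n]_\alpha=a_n[G]_\alpha+b_n,\qquad a_n=\prod_{i<n}\frac{\chi'(x_{i+1})^{\alpha_1}}{\nu_i}>0.
\end{equation}
Here $a_n$ and $b_n$ are given by $K$-definable functions, not depending on $G$, of the $[G]_\beta$ with $\beta\le\alpha$ componentwise and $\beta\neq\alpha$. For $\alpha=\iota$ we have $b_n=0$.

If $G\in M[[X]]$, the differences $\Delta_n=G_n-F_n$ satisfy
\begin{equation}\label{eq:delta}
\Delta_{n+1}=\log\big(1+(\Delta_n\circ\theta_n)\exp(-F_{n+1})\big).
\end{equation}

\begin{remark}\label{rmk:persist}
Let $S\subseteq\bN^d$ be non-empty and downward closed for the componentwise order. If $[\Delta_n]_S$ has its entries in $\co_n$, then $[\Delta_{n+1}]_S$ has its entries in $\co_{n+1}$. To see this, read \eqref{eq:delta} modulo the monomials with exponent outside $S$, and use \eqref{eq:flat}.
\end{remark}

The next lemma measures the effect, two steps later, of adding the constant $\varepsilon\mu_N$ to $F_N$. Given $N$, put
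\[
A=\chi'(x_{N+2}),\qquad B=\mu_{N+1}[F_{N+2}]_\iota.
\]
Let $w=(A,B)$ in case (N) and $w=B$ in case (H). The quotient $B/\mu_{N+1}$ is a unit of $\cO_{N+2}$, so $1/B\in\co_{N+2}$. In case (N) we have $A=1/\psi'(x_{N+1})\ge x_{N+1}$, so $A\succ B^k$ for every $k$. In particular, $w^\beta\ge B^2$ for $\beta\notin\{0,\iota\}$.

\begin{lemma}\label{lem:scaling}
Let $\varepsilon>0$ be infinitesimal, and let
\[
U=\big(\log(1+\varepsilon\mu_N\exp(-F_{N+1}))\circ\theta_{N+1}\big)\cdot\exp(-F_{N+2}).
\]
Then $[U]_\beta\asymp\varepsilon w^\beta/\mu_{N+1}$ for every $\beta$.
\end{lemma}

\begin{proof}
Let $E=\exp(F_{N+2})/\mu_{N+1}\in\cO_{N+2}[[X]]$. Then $[E]_0=1$ and $\mu_{N+1}[E]_\iota=B$. By \eqref{eq:common},
\[
U=\frac{\log(1+\varepsilon\exp(-W))}{\mu_{N+1}E},\qquad\text{where}\quad W=c(\theta_{N+1})+\mu_{N+1}(E-1).
\]
Divide each variable by the corresponding entry of $w$, and compute modulo $\co[[X]]$. The series $E$ becomes $1$. The series $\mu_{N+1}(E-1)$ becomes $X^\iota$, because $\mu_{N+1}/w^\beta\in\co_{N+2}$ for $\beta\notin\{0,\iota\}$.

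In case (N), the series $\theta_{N+1}$ becomes $\xi$. For this we need the germs $q_i=\chi^{(i)}/(\chi')^i$ to tend to $0$ for $i\ge2$. That follows from $\chi'\to+\infty$, $q_2=-(1/\chi')'$ and $q_{i+1}=q_i'/\chi'+iq_iq_2$.

So $\mu_{N+1}U/\varepsilon$ becomes $\exp(-\xi-\tau)$ in case (N) and $\exp(-\xi)$ in case (H). All the coefficients of these two series are non-zero real numbers.
\end{proof}

\subsection{Perturbing the logarithm}
Fix a box $Q=\{0,\dots,k\}^d$ with $k\ge1$, ordered lexicographically with the first coordinate dominant. Its first two elements are $0$ and $\iota$. Its initial segments are downward closed for the componentwise order. Put
\[
I_{n,\iota}=[x_n^{-3},x_n],\qquad I_{n,\beta}=[-x_n,x_n]\quad\text{for }\beta\notin\{0,\iota\}.
\]

\begin{definition}
Let $S$ be a non-empty initial segment of $Q$. A series $G$ over a model of $T$ extending $K$ is \emph{$S$-admissible} if
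\begin{enumerate}
\item $[G]_0$ realizes the same cut over $K$ as $[F_0]_0$, so that all the $G_n$ are defined;
\item $[G_n]_\beta\in I_{n,\beta}$ for all $\beta\in S\setminus\{0\}$ and all large $n$.
\end{enumerate}
We call $S$ \emph{determined} if $[G]_S$ has the same $T$-type over $K$ as $[F_0]_S$, for every $S$-admissible $G$ over every such model.
\end{definition}

By Lemma~\ref{lem:estimates}, $[F_n]_\beta+\co_n\subseteq I_{n,\beta}$ for all $n$ and all $\beta\ne0$.

\begin{lemma}\label{lem:omit}
Let $S\ne Q$ be determined, and let $\alpha=\min(Q\setminus S)$. Let $a_n,b_n$ be given by \eqref{eq:affine} for $G=F_0$. Then no $z\in K\gen{[F_0]_S}$ satisfies $a_nz+b_n\in I_{n,\alpha}$ for all large $n$.
\end{lemma}

\begin{proof}
Suppose that $z$ is such an element.

\emph{Case 1: $\alpha=\iota$.} Then $z\in K\gen{\mu_0}$. Put $z_n=a_nz>0$. We have $|\log z_n|\le3\log x_n$ for large $n$, and
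\[
\log z_n\in K+\log\mu_n+\log z_{n+1}.
\]
Using this twice, together with \eqref{eq:mu}, we get for large $N$
\[
\log z_N\in K+\mu_{N+1}+\log\mu_{N+1}+\log z_{N+2}\subseteq K+\mu_{N+1}(1+\co).
\]
Adjoin $\log\mu_0,\dots,\log\mu_{N-1}$ to $K(\mu_0,\log z)$. The resulting field contains $\mu_N$ and $\log z_N$, so its value group contains $v\mu_N$ and $v\mu_{N+1}$. For large $N$ this contradicts Lemma~\ref{lem:count} with $r=1$, which applies by Lemma~\ref{lem:towers}(1).

\emph{Case 2: $\alpha\ne\iota$.} We proceed in three steps.

\emph{Step 1: a new logarithm.} Write $z$ as the value at $[F_0]_S$ of a term over $K$. Let $V$ be the real span of the arguments of $\exp$ and of the values of $\log$ met in evaluating this term. Elements of $K+V$ with distinct values outside $vK$ are $\bR$-linearly independent modulo $K$. So only finitely many such values occur. Choose $N\ge1$ such that
\[
v\mu_N\notin v(K+V)\qquad\text{and}\qquad|a_{N+2}z+b_{N+2}|\le x_{N+2}.
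\]
With $B$ and $w$ as in Lemma~\ref{lem:scaling}, put
\[
\varepsilon=B^{1/2}\mu_{N+1}/w^\alpha,\qquad\delta=\varepsilon\mu_N.
\]
Since $w^\alpha\ge B^2$, the element $\varepsilon$ is infinitesimal. Thus $\delta\prec\mu_N$.

By the choice of $N$, the element $\mu_N$ is not in the real vector space $K+V+\mu_N\co$. So there is an $\bR$-linear map $\varphi:M\to\bR$ which vanishes on this space and has $\varphi(\mu_N)=1$. Let
\[
\sigma(u)=u+\varphi(u)\delta.
\]
This is an additive bijection, with inverse $u\mapsto u-\varphi(u)\delta$. It fixes $K+V+\cO$ pointwise. It also satisfies $\sigma(u)\sim u$ for $u\ne0$, because $\varphi(u)\neq0$ implies $u\succeq\mu_N\succ\delta$. In particular $\sigma$ preserves the order.

Put $\log^*=\sigma\circ\log$ and $\exp^*=\exp\circ\,\sigma^{-1}$. Then $\exp^*$ agrees with $\exp$ on $\cO$, and $\exp^*u>\exp(u/2)$ for infinite $u$. By \ref{F1}, these functions make the $T_\an$-reduct of $M$ into a model $M^*$ of $T$. It contains $K$ as a substructure, hence as an elementary substructure. As $\sigma$ fixes $V$, our term still takes the value $z$ at $[F_0]_S$ in $M^*$.

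\emph{Step 2: the effect on the Taylor series.} Compute the sequence $G_n$ for $G=F_0$ in $M^*$, and write the result as $F_n+\Delta_n$. As long as $[\Delta_n]_0\prec\mu_n$, we have $\varphi(\log(\mu_n+[\Delta_n]_0))=\varphi(\mu_{n+1})$ by \eqref{eq:mu}. In place of \eqref{eq:delta} we then get
\[
\Delta_{n+1}=\log\big(1+(\Delta_n\circ\theta_n)\exp(-F_{n+1})\big)+\varphi(\mu_{n+1})\delta,
\]
where the operations are those of $M$. The condition $[\Delta_n]_0\prec\mu_n$ will be visible at each stage.

For $n<N$ we have $\delta\in\cO_{n+1}$. Starting from $\Delta_0=0$ and using \eqref{eq:flat}, we find $\Delta_n\in\varphi(\mu_n)\delta+\co_n[[X]]$ for $1\le n\le N$. Thus $\Delta_N\in\delta+\co_N[[X]]$. From here on the recursion is \eqref{eq:delta}, since $\varphi(\mu_n)=0$ for $n>N$. The series $1+\delta\exp(-F_{N+1})$ is a unit of $\cO_{N+1}[[X]]$ with constant term $1+\varepsilon$. Therefore
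\begin{gather*}
\Delta_{N+1}\in\log\big(1+\delta\exp(-F_{N+1})\big)+\co_{N+1}[[X]],\\
\Delta_{N+2}=\log(1+Z)\quad\text{with}\quad Z\in U+\co_{N+2}[[X]],
\end{gather*}
where $U$ is the series of Lemma~\ref{lem:scaling}.

That lemma gives $[U]_\alpha\asymp B^{1/2}$. For $\beta\in S$ we have $w^\beta\le w^\alpha/B$, by the definition of the order on $Q$. So $[U]_\beta\preceq B^{-1/2}$, which lies in $\co_{N+2}$. Expanding $\log(1+Z)$, we conclude that
\begin{equation}\label{eq:threshold}
[\Delta_{N+2}]_\beta\in\co_{N+2}\quad\text{for }\beta\in S,\qquad[\Delta_{N+2}]_\alpha\asymp B^{1/2}\succ x_{N+2}.
\end{equation}

\emph{Step 3: the contradiction.} By \eqref{eq:threshold} and Remark~\ref{rmk:persist}, the series $F_0$ is $S$-admissible in $M^*$. As $S$ is determined, $[F_0]_S$ has the same type over $K$ in $M^*$ as in $M$. Write $a=a_{N+2}$ and $b=b_{N+2}$, and let $a^*,b^*$ be the corresponding elements computed in $M^*$. The inequality $|az+b|\le x_{N+2}$ is part of that type, with $z$ given by our term. Hence $|a^*z+b^*|\le x_{N+2}$.

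Let $y=[F_0]_\alpha$. Since $|ay+b|\le x_{N+2}$, we have $a(y-z)\preceq x_{N+2}$. Also $a^*\sim a$ by \eqref{eq:affine}, because $[\Delta_n]_0\prec\mu_n$ for all $n$. It follows that $a^*y+b^*\preceq x_{N+2}$. But $a^*y+b^*=[F_{N+2}]_\alpha+[\Delta_{N+2}]_\alpha$, which contradicts \eqref{eq:threshold}.
\end{proof}

\begin{proposition}\label{prop:independence}
If $G\in F_0+\co_0[[X]]$, then the coefficients of $G$ are independent over $K$.
\end{proposition}

\begin{proof}
We show by induction that every non-empty initial segment $S$ of $Q$ is determined and that $[F_0]_S$ is independent over $K$. For $S=\{0\}$ this follows from o-minimality and $\mu_0\notin K$.

Assume it for $S$, and let $\alpha$ be the next index. Lemma~\ref{lem:omit} shows that $[F_0]_\alpha\notin K\gen{[F_0]_S}$. Let $\tilde G$ be $(S\cup\{\alpha\})$-admissible. There is an isomorphism $j:K\gen{[F_0]_S}\to K\gen{[\tilde G]_S}$ over $K$ matching the coefficients. It carries $a_n,b_n$ to the corresponding elements for $\tilde G$.

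Let $z\in K\gen{[F_0]_S}$. By Lemma~\ref{lem:omit}, $a_nz+b_n$ lies above $I_{n,\alpha}$ for infinitely many $n$, or below it for infinitely many $n$. In the first case $z>[F_0]_\alpha$ and $j(z)>[\tilde G]_\alpha$, since $a_n>0$. In the second case both inequalities are reversed. So $j$ matches the cuts of $[F_0]_\alpha$ and $[\tilde G]_\alpha$, and $S\cup\{\alpha\}$ is determined.

Finally, the given $G$ is $Q$-admissible. Condition (1) holds because $[G]_0-c(x)\sim\mu_0$ and $v\mu_0\notin vK$. Condition (2) holds by Remark~\ref{rmk:persist}. Hence $[G]_Q$ is independent over $K$, and the box $Q$ was arbitrary.
\end{proof}

\section{Counting growth classes}

In this section we pass from one infinite point to several, and prove the inequality announced in the introduction. A series is \emph{close to $F$ at} an infinite point $(x,t)$ if it lies in $F_0+\co_0[[X]]$, where $F_0$ and $\co_0$ are formed at that point.

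\begin{lemma}\label{lem:several}
Let $p_1,\dots,p_s$ be infinite points with first coordinates in $K$. Suppose that their sequences \eqref{eq:mu} are pairwise disjoint towers over $K$. If $G^j$ is close to $F$ at $p_j$ for each $j$, then the coefficients of $G^1,\dots,G^s$ are jointly independent over $K$.
\end{lemma}

\begin{proof}
Let $\bar g$ be a finite tuple of coefficients of $G^1$, with distinct indices. It is independent over $K$ by Proposition~\ref{prop:independence}. By induction on $s$, it suffices to show that the other towers remain towers over $K\gen{\bar g}$.

Suppose that a positive $z\in K\gen{\bar g}$ has the value of a term of one of them. Then $z\notin K$, and $z$ begins a tower over $K$ disjoint from that of $p_1$. By Lemma~\ref{lem:towers}(3), the sequence of $p_1$ is a tower over $K\gen z$. So $\bar g$ is independent over $K\gen z$, by Proposition~\ref{prop:independence}. This is impossible for $z\in K\gen{\bar g}\setminus K$.
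\end{proof}

Let $\omega(s)=2s/(1+s^2)$. Let $\cA$ be the smallest family of functions $\bR^n\to\bR$, $n\in\bN$, which is closed under composition and contains
\begin{enumerate}
\item all total $C^\infty$ functions definable in $\Rae$;
\item the functions $(u,s)\mapsto(\partial^\alpha F)(x_*+u^2,\omega(s)^2)$, with $s$ omitted in case (H).
\end{enumerate}
The $n$-ary members of $\cA$ form an $\bR$-algebra $\cA_n$ of $C^\infty$ functions, closed under partial derivatives. Since $\omega(\bR)=[-1,1]$, the real field expanded by $\cA$ has the same definable sets as $(\Rae,F)$.

\begin{proposition}\label{prop:inequality}
Let $\bar a\in M^n$ and $f_1,\dots,f_l\in\cA_n$. Then $\bR\gen{f_1(\bar a),\dots,f_l(\bar a)}$ meets at most $n$ growth classes.
\end{proposition}

\begin{proof}
\emph{Step 1: an upper bound for the rank.} Choose $k\ge1$ greater than the order of every derivative of $F$ used in building the $f_i$. For an infinite point $p$, let $\jet(p)$ be the tuple of the $k^d$ elements $\partial^\alpha F(p)$ with $\alpha\in\{0,\dots,k-1\}^d$.

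Consider the orbits of infinite points under $(x,t)\mapsto(\psi(x),t)$ in case (N), and under $x\mapsto F(x)$ in case (H). The model $\bR\gen{p,\jet(p)}$ depends only on the orbit of $p$. In case (N) this follows by differentiating \eqref{eq:common}. In case (H), differentiating $F\circ F=\log$ shows that the model does not grow when $x$ is replaced by $F(x)$. By \eqref{eq:common}, it is unchanged when $x$ is replaced by $F(F(x))$.

Now evaluate the $f_i(\bar a)$ step by step, starting from $\bR\gen{\bar a}$. At a point with finite first coordinate, the derivatives of $F$ are given by $T$-definable functions. At an infinite point we adjoin its jet, which adds nothing if its orbit has been met before. We obtain a model $L$ of $T$ containing the $f_i(\bar a)$, with
\[
\rk(L/\bR)\le n+k^d|P|,
\]
where $P$ is a set of representatives of the orbits met. The model $L$ contains every point of these orbits together with its jet.

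If $y_1,\dots,y_q\in L$ lie in distinct growth classes, their sequences of iterated logarithms are disjoint towers over $\bR$. So they are independent, by Lemma~\ref{lem:towers}. We may therefore choose them to represent all the growth classes meeting $L$. Put $K=\bR\gen{y_1,\dots,y_q}$. We must show that $q\le n$.

\emph{Step 2: clusters.} We are free to move the points of $P$ within their orbits. Let $(x',t')\in P$, say with $x'\approx y_i$. We choose a \emph{base} for this point, that is, an infinite $x\in\bR\gen{y_i}$ with $\psi_m(x')\asymp\psi_m(x)$ for all large $m$. In case (N), if $\log_ax'\asymp\log_by_i$, we take $x=\exp_a\log_by_i$. In case (H) we first move the point so that $x'\asymp\log_by_i$ for some $b$, and take $x=\log_by_i$. Lemma~\ref{lem:close} shows that these are bases.

Suppose that two distinct bases satisfy $\psi_a(x)\asymp\psi_b(\tilde x)$. Then we move the points based at $x$ by $\psi_a$, move those based at $\tilde x$ by $\psi_b$, and give all of them the base $\psi_a(x)$. After finitely many such steps no two distinct bases are so related. In case (H) each growth class then contains at most one base.

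Two points of $P$ belong to the same \emph{cluster} if they have the same base $x$ and, in case (N), their second coordinates differ by at most $1/\psi_m(x)$ for some $m$. This is an equivalence relation. Apply a high iterate of $\psi$ to all points and bases; this does not change the clusters. Give the $j$-th cluster the \emph{centre} $p_j=(x,t)$, where $x$ is its base and $t$ is the second coordinate of one of its members. By Lemma~\ref{lem:close} we may assume that
\begin{equation}\label{eq:cluster}
\text{every member of the cluster is within $x^{-m}$ of $p_j$, for all $m\in\bN$.}
\end{equation}

\emph{Step 3: the towers of the centres.} Let $(x,t)$ be a centre, with $x\in\bR\gen{y_i}$. Its sequence $(\mu_m)$ is a tower over $\bR\gen x=\bR\gen{y_i}$, by Lemma~\ref{lem:istower}. So are the sequences $(\log_my_{i'})_m$ for $i'\neq i$. These towers lie in distinct growth classes, so they are disjoint. By Lemma~\ref{lem:towers}(3), $(\mu_m)$ is a tower over $K$.

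The towers of distinct centres are disjoint. In case (H) they lie in distinct growth classes. In case (N), suppose that $\mu(\psi_a(x),t)\asymp\mu(\psi_b(\tilde x),\tilde t)$ for two centres. Taking logarithms gives $\psi_{a+1}(x)\asymp\psi_{b+1}(\tilde x)$, so $x=\tilde x$ and $a=b$. It also shows that $F(x_{a+1},t)-F(x_{a+1},\tilde t)$ is finite. Since $\partial_tF(x_{a+1},\cdot)\ge x_{a+2}^2$, we get $|t-\tilde t|\le1/x_{a+2}$. So the two clusters coincide.

\emph{Step 4: divided differences.} We use the notation of case (N); in case (H) the second coordinates are omitted. Let $Y_j$ and $Z_j$ be the sets of first and of second coordinates of the members of the $j$-th cluster. Adjoin to $L$ the jets at the points of $Y_j\times Z_j$ outside that cluster, for each $j$. The resulting model $L'$ satisfies
\begin{equation}\label{eq:upper}
\rk(L'/\bR)\le n+k^d\sum_j|Y_j\times Z_j|.
\end{equation}

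List the elements of $Y_j$ as $u_0,u_1,\dots$ and those of $Z_j$ as $t_0,t_1,\dots$, repeating each element $k$ times. For $a<k|Y_j|$ and $b<k|Z_j|$, form the divided difference
\[
F[u_0,\dots,u_a;\,t_0,\dots,t_b].
\]
It is a rational expression in the nodes and in the jets on $Y_j\times Z_j$, so it lies in $L'$. By the Hermite--Genocchi formula, it lies between the extreme values of $\partial_x^a\partial_t^bF/(a!\,b!)$ on the rectangle spanned by the nodes. By \eqref{eq:cluster} and Lemma~\ref{lem:estimates}(2), it therefore differs from the Taylor coefficient of index $(a,b)$ at $p_j$ by less than every $x^{-m}$.

So these divided differences are distinct coefficients of a series close to $F$ at $p_j$. By Lemma~\ref{lem:several},
\[
\rk(L'/\bR)\ge q+k^d\sum_j|Y_j\times Z_j|.
\]
Comparison with \eqref{eq:upper} gives $q\le n$.
\end{proof}

\section{o-Minimality and growth}\label{sec:omin}

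In this section we deduce from Proposition~\ref{prop:inequality} that $(\Rae,F)$ is o-minimal, and we determine the growth of its definable functions. The functional equation is not used again here. A zero of a square system is \emph{regular} if the Jacobian determinant does not vanish there.

\subsection{Finiteness}

\begin{lemma}\label{lem:finite}
Every system $\Phi\in(\cA_n)^n$ has finitely many regular zeros.
\end{lemma}

\begin{proof}
Otherwise a sufficiently saturated $M$ contains a regular zero $\bar a$ with a non-real coordinate, say $a_1$. Then either $|a_1|$, or $1/|a_1-r|$ for some $r\in\bR$, is infinite. Call this infinite element $u$.

Choose positive $\eta_1,\dots,\eta_n$ such that each of $1/\eta_1,\dots,1/\eta_n$ exceeds all the iterated exponentials of $u$ and of the preceding ones. They can be taken as small as we wish. By the inverse function theorem, $\Phi(\bar a')=\bar\eta$ for some $\bar a'$ so close to $\bar a$ that the corresponding element $u'$ satisfies $u'\sim u$. Then $\bR\gen{\bar a',\Phi(\bar a')}$ meets $n+1$ growth classes, contradicting Proposition~\ref{prop:inequality}.
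\end{proof}

The principle that such finiteness is automatically uniform is due to Lion \cite{Lion}. We include a proof in the form we need.

\begin{lemma}\label{lem:uniform}
\leavevmode
\begin{enumerate}
\item For $\Phi\in(\cA_{l+n})^n$, the number of regular zeros of $\Phi(u,\cdot)$ is bounded as $u$ ranges over $\bR^l$.
\item For $f\in\cA_{l+n}$, the number of connected components of the zero set of $f(u,\cdot)$ is bounded as $u$ ranges over $\bR^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on $l$, for all $n$ at once. The case $l=0$ is Lemma~\ref{lem:finite}. By adding an unknown which inverts the Jacobian determinant, we may assume that all zeros are regular.

Write $u=(u',s)$. The set $C_{u'}=\{(s,z):\Phi(u',s,z)=0\}$ is a closed one-dimensional submanifold of $\bR^{1+n}$ on which $s$ has no critical point. So $s$ is injective on each component, and the number of components bounds the number of zeros of $\Phi(u',s,\cdot)$.

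For $b\in\bR^{1+n}$, the squared distance $D_b$ to $b$ has a critical point on every component of $C_{u'}$. These critical points are the zeros of the square system
\[
\Psi_b=\big(\Phi,\ \det\partial(\Phi,D_b)/\partial(s,z)\big),
\]
and the non-degenerate ones are regular zeros. By Sard's theorem, for each $u'$ and almost every $b$ they are all non-degenerate. The set of exceptional pairs $(u',b)$ is $\sigma$-compact. So by Fubini's theorem a single $b$ works for almost every $u'$.

The induction hypothesis, applied to $\Psi_b$ with parameters $u'$, now gives a bound valid for almost every $u'$ and every $s$. It is valid for all $u$, since regular zeros persist under small changes of the parameters.

(2) Suppose that the zero set has at least $j$ components. Then it is a union of $j$ disjoint non-empty closed sets. Choose disjoint open neighbourhoods $U_1,\dots,U_j$ of them, and $R$ such that each of the closed sets meets the ball $|z|<R$. Let $g=\lambda f(u,z)^2+|z|^2$. For large $\lambda$, the compact set $\{g\le4R^2\}$ lies in $\bigcup U_i$.

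Let $\eta$ be a small regular value of $\nabla g$. On each compact set $U_i\cap\{g\le4R^2\}$, the function $g-\eta\cdot z$ attains its minimum at an interior point. So $\nabla g-\eta$ has at least $j$ regular zeros. Apply (1) with parameters $(u,\lambda,\eta)$.
\end{proof}

Let $\cS$ be the family of coordinate projections of zero sets of functions in $\cA$.

\begin{proposition}\label{prop:omin}
The structure $(\Rae,F)$ is o-minimal. Every definable set is obtained from members of $\cS$ by finitely many unions, intersections, projections and closures.
\end{proposition}

\begin{proof}
The family $\cS$ contains the semialgebraic sets, and it is closed under intersections, products and linear bijections. Each member is a projection of the zero set of a $C^\infty$ function whose graph is in $\cS$. By Lemma~\ref{lem:uniform}(2), the intersections of a given member with affine subspaces have boundedly many components.

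Thus $\cS$ is an o-minimal weak structure determined by its smooth functions, in the sense of \cite{W99}. Wilkie's theorem of the complement \cite[Thm.~1.8]{W99} states that the Charbonnel closure of such a family is an o-minimal structure. That closure is built from $\cS$ by the operations listed.
\end{proof}

\subsection{Growth of definable functions}
Proposition~\ref{prop:inequality} concerns terms. To apply it to all definable functions we use a form of Wilkie's approximation by successively smaller parameters.

In this subsection a \emph{model} is an elementary extension of the o-minimal structure $(\Rae,F)$, and $M[\bar\varepsilon]$ denotes definable closure in its theory. A \emph{flag over $M$} is a tuple $\bar\varepsilon$ of positive elements of an elementary extension, such that each $\varepsilon_i$ is smaller than every positive element of $M[\varepsilon_1,\dots,\varepsilon_{i-1}]$. Bounded definable functions have one-sided limits. Hence every element of $M[\bar\varepsilon]$ which is bounded by an element of $M$ has a standard part in $M$.

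Let $D\subseteq\bR^n$ be closed and definable. A set $Z\subseteq\bR^{n+k}$ in $\cS$ \emph{represents} $D$ if, for every model $M$, every flag $\bar\varepsilon$ of length $k$ over $M$ and every $a\in M^n$:
\begin{enumerate}[label=(\alph*)]
\item if $a\in D$, then $a$ lies in the fibre $Z_{\bar\varepsilon}$;
\item if $a\notin D$, then some ball about $a$ with radius in $M^{>0}$ is disjoint from $Z_{\bar\varepsilon}$.
\end{enumerate}

\begin{lemma}\label{lem:represent}
Every closed definable set is represented.
\end{lemma}

\begin{proof}
Zero sets of functions in $\cA$ represent themselves, with $k=0$. The number $k$ can always be increased by adding dummy variables at the end. Represented sets are then closed under finite unions, finite intersections, permutations of coordinates and products with $\bR$. So their projections form a family which contains $\cS$ and is closed under finite unions, finite intersections and projections. By Proposition~\ref{prop:omin}, it remains to show that the closure of a member of this family is represented.

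Let $Z$ represent $D\subseteq\bR^{n+l}$, and let $D'$ be the closure of the projection of $D$ to $\bR^n$. Define $Z'\in\cS$ by
\[
Z'_{\gamma,\gamma',\bar\varepsilon}=\{x:\exists(x',y)\in Z_{\bar\varepsilon},\ |x-x'|\le\gamma,\ \gamma'|y|\le1\}.
\]
Let $(\gamma,\gamma',\bar\varepsilon)$ be a flag over $M$, and let $a\in M^n$.

If $a\in D'$, there is $(x',y)\in D$ in $M[\gamma]$ with $|a-x'|\le\gamma$. It satisfies $\gamma'|y|\le1$, and it lies in $Z_{\bar\varepsilon}$ by (a) over $M[\gamma,\gamma']$. This proves (a) for $Z'$.

If $a\notin D'$, choose $r\in M^{>0}$ such that the ball of radius $3r$ about $a$ misses $D'$. Suppose that some $x$ with $|x-a|<r$ lies in the fibre of $Z'$. We may take $x$ and a witness $(x',y)$ in $M[\gamma,\gamma',\bar\varepsilon]$. The witness has a standard part in $M[\gamma,\gamma']$, which lies in $D$ by (b) for $Z$. Its projection is within $2r$ of $a$, a contradiction.
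\end{proof}

\begin{proposition}\label{prop:growth}
Let $g$ be a unary function definable in $(\Rae,F)$ and tending to $+\infty$. Then $g(b)\approx b$ for every infinite element $b$ of a model $M$.
\end{proposition}

\begin{proof}
Let $D$ be the graph of $1/g$ over a closed half-line on which $g$ is continuous and positive. Let $Z$ represent $D$, and write
\[
Z_{\bar\varepsilon}=\{(x,y):\exists\bar u\ \ f(x,y,\bar u,\bar\varepsilon)=0\},
\]
with $f\in\cA$, $\bar u$ of length $l$ and $\bar\varepsilon$ of length $k$. Take a flag $(\bar\varepsilon,\gamma,\gamma',\eta_0,\dots,\eta_l)$ over $M$, and work in the model it generates. For $z=(y,\bar u)$, put
\[
\Phi(z)=y^2+\gamma|\bar u|^2+f(b,z,\bar\varepsilon)^2/\gamma'.
\]
The function $\Phi(z)-\bar\eta\cdot z$ is continuous and coercive. Let $z=(y,\bar u)$ now be a point where it is minimal.

By (a), $f(b,\cdot,\bar\varepsilon)$ has a zero $(1/g(b),\bar u_0)$ in $M[\bar\varepsilon]$. So the minimum is less than $1$. Since $\Phi(z)\ge\gamma|z|^2$, it follows that $|z|\le2/\sqrt\gamma$, and then that $\Phi(z)<2$. Thus $|y|<2$ and $f(b,z,\bar\varepsilon)^2<2\gamma'$. By continuity, the standard part of $z$ in $M[\bar\varepsilon,\gamma]$ is a zero of $f(b,\cdot,\bar\varepsilon)$. By (b), the standard part of $y$ in $M$ is therefore $1/g(b)$. Hence $1/y\sim g(b)$.

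The tuple $(b,z,\bar\varepsilon,\gamma,1/\gamma')$ has length $k+l+4$. The equation $\nabla\Phi(z)=\bar\eta$ expresses each $\eta_i$ as the value at this tuple of a function in $\cA$. The inverses of the $k+l+3$ entries of the flag lie in distinct growth classes, none of which meets $M$. By Proposition~\ref{prop:inequality}, $b$ and $1/y$ can contribute only one further class between them. So $b\approx1/y\approx g(b)$.
\end{proof}

\section{Non-transserial o-minimal theories}

We now complete the proofs of the main theorems.

\subsection{Existence of examples}

\begin{lemma}\label{lem:existence}
Equation \eqref{eq:nested} has an analytic family of solutions.
\end{lemma}

\begin{proof}
Choose $b>1$ such that on $[b,\infty)$ the function $\psi$ is analytic, $\psi'>0$, $\psi>1$ and $\exp(2\psi(x))<x$. Then $\chi=\psi^{-1}$ satisfies $\chi(b)>b+1$. For $t\in(-2,3)$ put $\gamma(t)=(t+3)/10$.

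The functions $x+\gamma(t)$ and $x+\exp(\psi(x)+\gamma(t))$ lie strictly between $x$ and $2x$ and have positive $t$-derivative. Using a cut-off function of $x$, form a smooth convex combination $F^\circ$ of them which equals the first for $b<x\le b+1$ and the second for $\chi(b)\le x<\chi(b+1)$. It satisfies \eqref{eq:nested} for $\chi(b)<x<\chi(b+1)$. Extend it to $(b,\infty)\times(-2,3)$ by that equation. The inequalities $x<F^\circ<2x$ and $\partial_tF^\circ>0$ persist.

Let $\Omega\subseteq\bR^2$ be the open set of points $(x,F^\circ(x,t))$, and regard $t$ as a smooth function on it. The map
\[
\Theta(y,z)=(\chi(y),\chi(y)+e^z)
\]
is an analytic diffeomorphism of $\Omega$ onto its part over $x>\chi(b)$. In the smooth coordinates $(x,t)$ it is $(x,t)\mapsto(\chi(x),t)$. So the quotient $\Omega/\Theta$ is an analytic manifold diffeomorphic to $S^1\times(-2,3)$.

By Grauert's theorem \cite{Grauert}, this manifold embeds analytically into a Euclidean space. Polynomial approximation then gives an analytic function on it which is $C^1$-close to $t$ on $S^1\times[-1,2]$. Its lift $u$ is $\Theta$-invariant, and satisfies $|u-t|<1/2$ and $\partial_zu>0$ on the region $-1\le t\le2$. For $s$ near $[0,1]$, define $F(x,s)$ by $u(x,F(x,s))=s$ within that region. Then $F$ is analytic, $\partial_sF>0$ and $F<2x$. The invariance of $u$ gives \eqref{eq:nested}.
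\end{proof}

The next lemma records the familiar fact that $\bT$ contains no nested series. For the structure of $\bT$ we refer to \cite[App.~A]{ADH}. We write $\ell_k=\log_kx\in\bT$.

\begin{lemma}\label{lem:notinT}
Let $(p,r)$ be $(1,1/2)$ or $(2,1)$, and let $y\in\bT$ be infinite. There is no sequence $(f_n)$ in $\bT$ with $f_n=(\log_{pn}y)^r+\exp f_{n+1}$ and $f_n\sim(\log_{pn}y)^r$ for all $n$.
\end{lemma}

\begin{proof}
There is an integer $s$ such that $\log_ky-\ell_{k+s}$ is infinitesimal for large $k$. Suppose that $(f_n)$ exists, and let $\mathfrak d_n$ be the leading monomial of $\exp f_n$. Then $\log\mathfrak d_n$ is the purely infinite part of $f_n$. For large $n$ we have
\[
f_n\in\ell_{pn+s}^r+\exp f_{n+1}+\co,\qquad1\prec\exp f_{n+1}\prec\ell_{pn+s}^r.
\]
So the support of $\log\mathfrak d_n$ contains the two distinct monomials $\ell^r_{pn+s}$ and $\mathfrak d_{n+1}$.

In $\bT$, a sequence of monomials each of which occurs in the logarithm of its predecessor eventually consists of monomials $\ell_k$. This follows by induction on exponential height. But $\log\ell_k$ is a single monomial, a contradiction.
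\end{proof}

\subsection{Failure of transseriality}

\begin{proposition}\label{prop:nontransserial}
In case \textup{(N)}, let $f(x,s)=F(x,1-1/s)-x$. Let $M$ be a model and $O$ a proper $\mathrm{Th}(\Rae,F)$-convex subring. If $x>O$ and $2\le s\in O$, then $\dagger^kf(x,s)>O$ for every $k\in\bN$.
\end{proposition}

\begin{proof}
We use $x_n$, $\cO_n$ and $\co_n$ as in Subsection~\ref{ssec:series}. The function $\chi$ maps large elements of $O$ into $O$, so $x_n>O$ for all $n$. Hence $s$ is a unit of every $\cO_n$.

Let $P_n\in M[[\tau]]$ be the Taylor series at $s$ of $u\mapsto F(x_n,1-1/u)$. By Lemma~\ref{lem:estimates}, $P_n\in\cO_n[[\tau]]$, and $P_n'$ is a unit of this ring with positive constant term. The functional equation gives $P_n'=\exp(P_{n+1})P_{n+1}'$. Consequently $1/P_n'\in\co_{n+1}[[\tau]]$, and
\[
\dagger P_n'=P_{n+1}'+P_{n+2}'+\dagger P_{n+2}'\in P_{n+1}'+\cO_{n+2}[[\tau]].
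\]

We claim that for $k\ge1$ the Taylor series of $\dagger^kf(x,\cdot)$ at $s$ lies in $P_k'(1+\co_{k+1}[[\tau]])$. For $k=1$ it equals $P_1'$, since the series of $f$ is $\exp P_1$. If the claim holds for $k$, then the series of $\dagger^{k+1}f$ lies in
\[
\dagger P_k'+\co_{k+1}[[\tau]]\subseteq P_{k+1}'+\cO_{k+2}[[\tau]]\subseteq P_{k+1}'(1+\co_{k+2}[[\tau]]).
\]
This proves the claim. Taking constant terms gives $\dagger^kf(x,s)>x_{k+1}>O$. The same inequality holds for $k=0$, by Lemma~\ref{lem:estimates}(1).
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Analytic families exist by Lemma~\ref{lem:existence}, and (1) is Proposition~\ref{prop:omin}.

Let $g$ be definable and tend to $+\infty$, and let $b$ be infinite. Proposition~\ref{prop:growth} gives $\log_kg(b)\asymp\log_lb$ for some $k,l$. Hence $\log_{k+1}g(b)\sim\log_{l+1}b$. By o-minimality the same relation holds between the germs, which proves (2). Assertion (3) follows from Proposition~\ref{prop:nontransserial}.

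For the two particular choices of $\psi$ we have $\psi_n(x)=(\log_{pn}(x^{1/r}))^r$, with $(p,r)$ as in Lemma~\ref{lem:notinT}. By that lemma and \ref{F3}, there is no asymptotic solution in $\cH$. The Hardy field of $(\Rae,F)$ contains the germs $F(\psi_n(x),0)$. An embedding of ordered exponential fields into $\bT$ would send them to a sequence excluded by the same lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The structure has the same definable sets as $(\Rae,F)$ in case (H), so it is o-minimal by Proposition~\ref{prop:omin}.

Let $g$ be definable and tend to $+\infty$. By Proposition~\ref{prop:growth} and o-minimality, $\rho_k(g)\asymp\rho_l(x)$ for some $k,l$, and we may take $k$ even. We have $\rho_{2j}=\log_j$ and $\rho_{2j+1}=\log_{j+1}\circ\,h$. Taking one more logarithm gives the stated alternative, and exponential boundedness follows from it.

Finally, Lemma~\ref{lem:estimates}(1) gives $\log_{j+1}x\prec\log_{j+1}h\prec\log_jx$ for every $j$. So $h$ has no level.
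\end{proof}

\begin{remark}
Combined with \cite[Thm.~A]{Freni}, Theorem~\ref{thm:A} shows that the description of types recalled in the introduction fails for $\mathrm{Th}(\Rae,F)$. In the terminology of that paper, this theory has one-dimensional wim-constructible extensions, and also one-dimensional residually constructible extensions, without the gne-property.
\end{remark}

\end{document}
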